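\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\e}{\mathsf{e}}

\begin{document}
\title{Testing Affine-Invariant Properties Beyond Prime Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hereditary affine-invariant and linear-invariant properties of functions on $\F_p^n$ are known to be testable for every fixed prime $p$. We prove this over every finite field. We also show that on all abelian groups of a given exponent, any property defined by forbidding affine patterns of finite complexity is testable with one-sided error, even if there are infinitely many patterns and their complexities are unbounded. The same holds for arbitrary affine patterns on intervals of integers.

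These results come from induced arithmetic removal lemmas, of a kind that Fox, Tidor and Zhao conjectured for arbitrary abelian groups. We show that in such generality induced removal is false: it fails for six colored cubes in cyclic groups. Our proofs repair a function by mapping its whole domain at random into a limit object.
\end{abstract}

\section{Introduction}

A property tester reads a few values of its input and must tell inputs that have a property from inputs that are far from having it. The subject began with the linearity test of \cite{BLR}, and one of its lasting aims has been to find out which properties need only a constant number of queries. For dense graphs and one-sided error, the answer is essentially the hereditary properties \cite{AS08}.

The parallel question for functions on $\F_p^n$ was raised in \cite{KS08,BGS10}. Bhattacharyya, Fischer and Lovett \cite{BFL12} proved testability for properties defined by affine constraints of complexity less than $p$, and Tidor and Zhao \cite{TiZ19} eventually settled the question over prime fields. Here we treat the other finite fields, the groups of bounded exponent, and the integers. We need some definitions to state the results.

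\subsection{Testability and Invariances}

Throughout, $R$ is a positive integer and $\Lambda$ is a finite commutative principal ideal ring. The main examples are $\Lambda=\F_q$ and $\Lambda=\Z/m\Z$. In the second case the finite $\Lambda$-modules are exactly the finite abelian groups of exponent dividing $m$. We will use the standard fact that every finite $\Lambda$-module is a direct sum of cyclic modules.

Let $\cP$ be a property of functions $f:V\to[R]$, where $V$ ranges over finite $\Lambda$-modules. Two functions are {\em $\eps$-close} if they differ on at most an $\eps$ fraction of the domain, and $f$ is {\em $\eps$-far} from $\cP$ if it is not $\eps$-close to a member of $\cP$. We call $\cP$ {\em testable} if for each $\eps>0$ some algorithm, whose number of queries is bounded independently of $V$, accepts every $f\in\cP$ with probability $1$ and rejects every $\eps$-far $f$ with probability at least $2/3$.

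Over a field, $\cP$ is a {\em subspace hereditary linear-invariant} property if $f\circ L\in\cP$ for every $f\in\cP$ and every injective linear map $L$ into the domain of $f$. Affine-invariant properties that pass to affine subspaces are a special case.

\subsection{Hereditariness and Induced Constraints}

Hereditary properties are conveniently described by the patterns they forbid.

\begin{definition}[Induced constraints]
An {\em induced constraint} on $\ell$ variables is a finite list of linear forms $a_i\in\Lambda^\ell$ with labels $\sigma_i\in[R]$. It is {\em affine} if the coefficient of $X_1$ in every form is $1$. An {\em occurrence} of it in $f:V\to[R]$ is a tuple $x\in V^\ell$ with $f(a_i(x))=\sigma_i$ for all $i$, and its {\em density} in $f$ is the fraction of tuples that are occurrences. For a collection $\cA$ of constraints, $f$ is {\em $\cA$-free} if no member of $\cA$ has an occurrence in $f$.
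\end{definition}

\begin{definition}[Admissibility]
An element $u$ of a module $U$ is {\em primitive} if some linear map $U\to\Lambda$ sends it to $1$. Two forms $a,b\in\Lambda^\ell$ are {\em independent} if $(a,b):\Lambda^\ell\to\Lambda^2$ is onto. A constraint is {\em admissible} if its forms are primitive and any two of them are either independent or unit multiples of each other.
\end{definition}

Over a field, primitive means nonzero, and every constraint without a zero form is admissible. Over $\Z/m\Z$, primitive means of order $m$, and independence is the usual finite complexity condition modulo each prime dividing $m$. Cubes are admissible for every $m$, and $k$-term progressions are admissible when $m$ has no prime factor below $k$.

\subsection{Main Result}

\begin{theorem}[Main theorem]\label{thm:main}\
\begin{enumerate}
\item For every (possibly infinite) collection $\cA$ of admissible induced affine constraints over $\Lambda$, being $\cA$-free is testable on the class of all finite $\Lambda$-modules.
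\item Over every finite field, every subspace hereditary linear-invariant property is testable.
\end{enumerate}
\end{theorem}

The main theorem of \cite{BFL12} is the first part for $\Lambda=\F_p$ and complexity less than $p$. The testability theorem of \cite{TiZ19} is the second part for prime fields. Our proof gives no explicit bound on the number of queries.

Two further theorems describe what happens without a bound on the exponent. For an affine constraint with integer coefficients we may assume, after reparametrizing, that the forms span $\mathbb{Q}^\ell$. It then has $O(N^\ell)$ occurrences $x\in\Z^\ell$ in a function on $[N]$, and we define its density as their number divided by $N^\ell$.

\begin{theorem}[The integers]\label{thm:Z}
Let $\cA$ be any collection of induced affine constraints over $\Z$. For every $\eps>0$ there are a finite $\cA_\eps\subseteq\cA$ and $\delta>0$ such that, for all $N$, every $f:[N]\to[R]$ that is $\eps$-far from being $\cA$-free contains a member of $\cA_\eps$ with density greater than $\delta$. In particular, $\cA$-freeness can be tested with one-sided error and a number of queries independent of $N$.
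\end{theorem}

\begin{theorem}[Failure in cyclic groups]\label{thm:fail}
There are a collection $\cA$ of six induced affine constraints over $\Z$, admissible over every $\Z/m\Z$, and functions $f_k:\Z/3^k\Z\to[2]$, with the following properties. Every member of $\cA$ has density at most $44\cdot3^{1-k}$ in $f_k$, but every $\cA$-free function differs from $f_k$ on at least a third of the points.
\end{theorem}

\subsection{Overview of the Proof}

We obtain Theorem \ref{thm:main} from a removal lemma. Call an occurrence $x$ {\em proper} if all its points $a_i(x)$ are primitive.

\begin{theorem}\label{thm:removal}
Let $\cA$ be a collection of admissible induced constraints over $\Lambda$, not necessarily affine. For every $\eps>0$ there are a finite $\cA_\eps\subseteq\cA$ and $\delta>0$ with the following property. If $V$ is a finite $\Lambda$-module and every member of $\cA_\eps$ has density at most $\delta$ in $f:V\to[R]$, then by changing $f$ at no more than $\eps|V|$ points, all of them primitive, one can obtain a function with no proper occurrence of any member of $\cA$.
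\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For the first part, define $f'$ on $\Lambda\oplus V$ by $f'(t,x)=f(x)$. All densities in $f'$ and $f$ agree. Suppose $g'$ is $\eps/|\Lambda|$-close to $f'$ and has no proper occurrences. Then $g(x)=g'(1,x)$ is $\eps$-close to $f$. It is also $\cA$-free, since an occurrence $(x_1,\dots,x_\ell)$ in $g$ gives the proper occurrence $((1,x_1),(0,x_2),\dots,(0,x_\ell))$ in $g'$. So if $f$ is $\eps$-far, some member of $\cA_{\eps/|\Lambda|}$ has density greater than $\delta$. The tester samples $O(1/\delta)$ tuples for each of these constraints and rejects if it finds an occurrence.

For the second part, query $c=f(0)$. For every $\ell\geq1$ and every $\sigma:\F_q^\ell\to[R]$ outside $\cP$ with $\sigma(0)=c$, take the constraint whose forms are the nonzero $u\in\F_q^\ell$, with labels $\sigma(u)$. Its proper occurrences are the linearly independent ones. Hence, for $n\geq1$, a function on $\F_q^n$ with value $c$ at $0$ is in $\cP$ exactly when it has no proper occurrence of these constraints. If $f$ is $\eps$-far, one of a fixed finite set of them has density greater than $\delta$. A random $\ell$-tuple is dependent with probability at most $q^{\ell-n}$, so for large $n$ sampling finds a proper occurrence. For the remaining $n$ we read all of $f$.
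\end{proof}

To prove Theorem \ref{thm:removal}, we take a sequence of counterexamples $f_n:V_n\to[R]$ and pass to a limit $f:V\to[R]$. The structured part of $f$ assigns to almost every point of $V$ a set of permitted values, in such a way that permitted values never form a forbidden pattern. We then return to one finite $V_n$, choose a random homomorphism $A:V_n\to V$, and change $f_n(x)$ if it is not permitted at $Ax$.

Few changes are needed provided that $A$ preserves a polynomial partition which approximates the permitted sets. So we condition on this event. The work lies in showing that the event has positive probability, and that the conditioning leaves each $Ax$ uniform in its cell.

\subsection{Previous Work}

Kaufman and Sudan \cite{KS08} proposed studying testability through invariance, and Bhattacharyya, Grigorescu and Shapira \cite{BGS10} conjectured that subspace hereditary properties are testable. After \cite{BFL12}, affine constraints of bounded complexity over $\F_p$ were handled in \cite{BFHHL}. Bhattacharyya and Bhowmick \cite{BB15} treated locally characterized affine-invariant properties over general finite fields.

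The closest works are \cite{FTZ19,TiZ19}. Fox, Tidor and Zhao \cite{FTZ19} proved Theorem \ref{thm:removal} for constraints of complexity one over $\F_q$; see \cite{Gla24} for a refinement. Tidor and Zhao \cite{TiZ19} allowed arbitrary constraints over $\F_p$. Their removal lemma eliminates the linearly independent occurrences, while ours eliminates all occurrences that avoid $0$. Both papers use the strong regularity method of \cite{AFKS}, with a Ramsey-theoretic patch near the origin.

The extension to general groups, including $\Z$, is posed as an open problem in \cite{FTZ19}. It is conjectured there, without a precise formulation, that induced removal holds in all abelian groups, subject to caveats about infinite complexity and trivial solutions. Theorems \ref{thm:removal} and \ref{thm:Z} establish such statements for bounded exponent and for affine constraints over $\Z$. Theorem \ref{thm:fail} is a counterexample that neither caveat excludes (see Section \ref{sec:fail}).

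\subsection{Further research}

Three questions are left open.
\begin{enumerate}
\item Can admissibility be dropped over $\Z/m\Z$? Patterns such as $(x,x+2y)$ in $(\Z/4\Z)^n$ are not controlled by Gowers norms.
\item Does Theorem \ref{thm:Z} have a version for constraints that are not affine?
\item Does induced removal for finitely many affine constraints hold in $\Z/p\Z$, uniformly in the prime $p$?
\end{enumerate}

\section{Map of the proof}

Several of our ingredients are borrowed. Proving removal with ultraproducts and density points is due to Elek and Szegedy \cite{ES12}, and repairing a finite object by sampling from a limit appears in \cite{LS10,AT10}. Limit polynomials are used as in \cite{TaZ12}, and dual functions go back to \cite{HK05}. The deep input for Theorem \ref{thm:removal} is the inverse theorem of Jamneshan, Shalom and Tao \cite{JST26}, which for fields is due to Tao and Ziegler \cite{TaZ12}. Section \ref{sec:tools} collects these tools.

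The proofs in \cite{BFL12,BFHHL,TiZ19} rest on an explicit equidistribution theory for polynomials of high rank over $\F_p$. Section \ref{sec:decomp} replaces it with three statements that hold for all modules.
\begin{itemize}
\item All dual functions of a finite system of polynomials are measurable with respect to one finite factor (Theorem \ref{thm:dual}). We prove this together with the fact that bias implies low rank. The latter half follows the sampling and correction argument of \cite{BV10,GT09,KL08}; related results beyond fields are in \cite{KZ20,Ebe21}.
\item For most $n$, every pattern of polynomial values on $V_n$, however large, occurs in the limit (Theorem \ref{thm:realize}). Over fields this is akin to the restriction theorem of \cite{BDR22}.
\item Every polynomial factor has a finite {\em closed} refinement, in which prescribing the cells of a configuration leaves each point uniform in its cell (Lemma \ref{lem:closed}).
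\end{itemize}
Section \ref{sec:count} uses these to prove Theorem \ref{thm:removal}. The random homomorphism takes the place of both subcell selection and patching. Section \ref{sec:unbounded} proves Theorems \ref{thm:fail} and \ref{thm:Z}.

\section{Tools of the Proof}\label{sec:tools}

\subsection{Functions and Norms}

Write $\e(t)=e^{2\pi it}$ and $\partial_hP(x)=P(x+h)-P(x)$. A map $P$ from an abelian group to $\R/\Z$ is a {\em polynomial of degree at most $d$} if all its $(d+1)$-fold derivatives vanish. If the exponent divides $m$, then $(1+\partial_h)^m=1$, so the operator $m\partial_h$ is a multiple of $\partial_h^2$. Thus $m^d\partial_hP=0$, and $P-P(0)$ takes values in $m^{-d}\Z/\Z$.

The Gowers norm of a real function $f$ on a finite abelian group is given by
$\|f\|_{U^k}^{2^k}=\E_{x,h_1,\dots,h_k}\prod_{\omega\in\{0,1\}^k}f(x+\omega\cdot h)$.

\begin{theorem}[Inverse theorem \cite{JST26}]\label{thm:inverse}
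For all $m,k\geq1$ and $\eta>0$ there is $\eta'>0$ such that the following holds. If $W$ is a finite abelian group of exponent dividing $m$, and $f:W\to[-1,1]$ has $\|f\|_{U^{k+1}}>\eta$, then $|\E_xf(x)\e(-P(x))|>\eta'$ for some polynomial $P$ of degree at most $k$.
\end{theorem}

\begin{lemma}\label{lem:gvn}
Let $b_1,\dots,b_r\in\Lambda^\ell$ be pairwise independent, with $r\geq2$. For a finite module $W$ and functions $f_j:W\to[-1,1]$, we have $|\E_{y\in W^\ell}\prod_jf_j(b_j(y))|\leq\min_j\|f_j\|_{U^{r-1}}$.
\end{lemma}
\begin{proof}
This is the usual argument. For $j\geq2$ choose $w_j\in\Lambda^\ell$ with $b_1(w_j)=1$ and $b_j(w_j)=0$. Replace $y$ by $y+\sum_{j\geq2}w_jh_j$ with uniform $h_j\in W$. The first factor becomes $f_1(b_1(y)+\sum_jh_j)$, and the $j$th does not depend on $h_j$. One application of Cauchy-Schwarz for each $h_j$ gives the bound $\|f_1\|_{U^{r-1}}$. The other bounds follow by symmetry.
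\end{proof}

\subsection{Limit Modules}

Fix a nonprincipal ultrafilter on the positive integers. Limits in $n$ are taken along it, and ``most $n$'' means a set of $n$ belonging to it. A {\em limit module} $V$ is an ultraproduct of finite $\Lambda$-modules $V_n$. It carries the Loeb probability measure $\mu$, which we call uniform. For a finite module $U$, the module $\Hom(U,V)$ is the ultraproduct of the $\Hom(U,V_n)$, so it is again a limit module.

We use the standard facts about Loeb measure (see \cite{ES12}). Fubini's theorem holds, every bounded measurable function is almost everywhere a limit of uniformly bounded functions on the $V_n$, and limits of surjective homomorphisms preserve measure. In particular, if $u\in U$ is primitive and $A\in\Hom(U,V)$ is uniform, then $Au$ is uniform.

\subsection{Polynomial Factors}

A {\em polynomial} of degree at most $d$ on a limit module $V$ will always mean a limit of polynomials $P_n:V_n\to M^{-1}\Z/\Z$ of degree at most $d$, with $M$ fixed. A {\em polynomial factor} is the partition of $V$ by the values of finitely many polynomials, and its degree is at most $d$ if theirs are. Cells of partitions are always nonempty. A set is {\em algebraic} if it is a union of cells of some polynomial factor. The next lemma is a qualitative form of Warning's theorem.

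\begin{lemma}\label{lem:warning}
Every nonempty algebraic set has positive measure.
\end{lemma}
\begin{proof}
Let $P$ be a finite tuple of polynomials of degree at most $d$ with values in $M^{-1}\Z/\Z$. Fix $x$ and put $t=M\cdot d!$. By Ramsey's theorem there is an $L$ with the following property. For any $h_1,\dots,h_L\in V$ there is a $t$-element set $J\subseteq[L]$ such that $(\prod_{i\in S}\partial_{h_i})P(x)$, for $S\subseteq J$ with $1\leq|S|\leq d$, has a value $c_{|S|}$ depending only on $|S|$. Since $M$ divides $\binom tj$ for $1\leq j\leq d$,
\[
P\Big(x+\sum_{i\in J}h_i\Big)=P(x)+\sum_{j=1}^d\binom tjc_j=P(x).
\]
For random $h_i$, each of the at most $2^L$ points $x+\sum_{i\in J}h_i$ is uniform. So the cell of $x$ has measure at least $2^{-L}$.
\end{proof}

\section{Decomposition Theorems}\label{sec:decomp}

\subsection{Systems and Profiles}

Our inductions on the degree produce polynomials in several variables, so we allow these from the start.

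\begin{definition}[Systems and profiles]
A {\em system} $\cQ$ of degree at most $d$ on $V$ is a finite list of polynomials $Q:\Hom(U_Q,V)\to\R/\Z$ of degree at most $d$, where each $U_Q$ is a finite module. For a finite module $U$, the {\em profile} of $A\in\Hom(U,V)$ is
\[
\cQ[A]=\big(Q(A\varphi)\big)_{Q\in\cQ,\ \varphi\in\Hom(U_Q,U)}.
\]
We fix a sequence $Q_n$ representing each $Q$, and define $\cQ_n[A]$ for $A\in\Hom(U,V_n)$ in the same way.
\end{definition}

Polynomials on $V$ itself are the case $U_Q=\Lambda$, where the profile lists the values $Q(Au)$ for $u\in U$. For any homomorphism $\varphi:U'\to U$, the entries of $\cQ[A\varphi]$ are among those of $\cQ[A]$.

For an integer vector $\lambda$, the {\em combination} $A\mapsto\lambda\cdot\cQ[A]$ is a polynomial of degree at most $d$ on $\Hom(U,V)$. Call a polynomial {\em $d$-reducible} if it is, at every point, a fixed function of finitely many polynomials of degree at most $d-1$. This property is preserved by composition with limits of homomorphisms. One finite system accounts for all reducible combinations.

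\begin{lemma}\label{lem:lower}
Let $\cQ$ have degree at most $d$, where $d\geq1$. There are a system $\cQ'$ of degree at most $d-1$ and a set $\mathcal N$ in the ultrafilter with the following property. For every finite module $U$ and every $\lambda$ such that $\lambda\cdot\cQ$ is $d$-reducible on $\Hom(U,V)$, there is a function $H$ with
\begin{align*}
\lambda\cdot\cQ[A]&=H(\cQ'[A])&&\text{for all }A\in\Hom(U,V),\\
\lambda\cdot\cQ_n[A]&=H(\cQ'_n[A])&&\text{for all }n\in\mathcal N,\ A\in\Hom(U,V_n).
\end{align*}
\end{lemma}
\begin{proof}
Call $U$ small if it is a direct sum of at most $d$ cyclic modules. There are finitely many small modules up to isomorphism, and $\lambda$ matters only modulo a fixed $M$. For each of the finitely many reducible combinations with $U$ small, choose polynomials of degree at most $d-1$ that determine it, and put them in $\cQ'$. This gives finitely many identities in the limit. Let $\mathcal N$ be the set of $n$ for which all of them hold over $V_n$.

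Now let $U=U_1\oplus\dots\oplus U_r$ with cyclic $U_i$, and let $P=\lambda\cdot\cQ$ be reducible. For $T\subseteq[r]$, let $\iota_T$ and $\rho_T$ be the inclusion of and the projection onto $U_T=\bigoplus_{i\in T}U_i$. Expand $P(A)$ in iterated derivatives at $0$ along the $r$ maps $A\iota_{\{i\}}\rho_{\{i\}}$, whose sum is $A$. Derivatives of order above $d$ vanish, so
\[
P(A)=\sum_{S\subseteq[r],\ |S|\leq d}\ \sum_{T\subseteq S}(-1)^{|S\setminus T|}P(A\iota_T\rho_T).
\]
The same formula holds over every $V_n$. For $|T|\leq d$, the map $B\mapsto P(B\rho_T)$ is a reducible combination on $\Hom(U_T,V)$, and $U_T$ is small. So $P(A\iota_T\rho_T)$ is a function of $\cQ'[A\iota_T]$, hence of $\cQ'[A]$. The same function works over $V_n$ for $n\in\mathcal N$.
\end{proof}

\subsection{Dual Functions}

For $z\in V$ and $B\in\Hom(U,V)$, let $(z,B)\in\Hom(\Lambda\oplus U,V)$ be the map $(t,u)\mapsto tz+Bu$.

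\begin{definition}[Dual functions]
A {\em dual function} of $\cQ$ is a function on $V$ of the form
\[
D(z)=\E_{B\in\Hom(U,V)}\Phi\big(\cQ[(z,B)]\big),
\]
where $U$ is any finite module and $\Phi$ is any complex function of the profile.
\end{definition}

\begin{theorem}\label{thm:dual}
The following hold for every limit module $V$.
\begin{enumerate}
\item[(a)] If $d\geq1$, and $P$ has degree at most $d$ and $\E\e(P)\neq0$, then $P$ is $d$-reducible.
\item[(b)] For every system $\cQ$ of degree at most $d$ there is a polynomial factor $\cC$ of degree at most $d$ such that every dual function of $\cQ$ is almost everywhere constant on each cell of $\cC$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (b) is trivial for $d=0$. Let $d\geq1$ and assume (b) in degree $d-1$ for all limit modules.

(a) Put $\beta=\E\e(P)$. For every $x$ we have $\E_h\e(\partial_hP(x))=\beta\e(-P(x))$. By the second moment method, for every $k$ there are $h_1,\dots,h_k$ with
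\[
\E_x\Big|\frac1k\sum_{i=1}^k\e(\partial_{h_i}P(x))-\beta\e(-P(x))\Big|^2\leq\frac1k.
\]
As $\beta\neq0$ and $P$ has finite range, rounding gives, for large $k$, a function $\tilde P$ of the $\partial_{h_i}P$ that equals $P$ outside a set of measure $2^{-d-2}$. For each value $t$ of $P$ put
\[
D_t(x)=\Pr_{y\in V^{d+1}}\Big[\sum_{\omega\in\{0,1\}^{d+1}\setminus\{0\}}(-1)^{|\omega|+1}\tilde P(x+\omega\cdot y)=t\Big].
\]
With $P$ in place of $\tilde P$ the sum equals $P(x)$, and each point $x+\omega\cdot y$ is uniform. Hence $P(x)=t$ if and only if $D_t(x)>1/2$. The $D_t$ are dual functions of the system $(\partial_{h_i}P)_i$, which has degree at most $d-1$. So $P$ agrees almost everywhere with a function of a factor of degree at most $d-1$. The set where they disagree is algebraic, and is therefore empty by Lemma \ref{lem:warning}.

(b) Take $\cQ'$ from Lemma \ref{lem:lower}, and a factor $\cC'$ for $\cQ'$ by induction. Let $\cC$ be $\cC'$ refined by the finitely many entries of $\cQ[z]$, where $z\in V=\Hom(\Lambda,V)$. By Fourier expansion of $\Phi$, it is enough to treat $D(z)=\E_B\e(P(z,B))$ for a combination $P$. We may assume that
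\[
\E_{z,B,B'}\e\big(P(z,B)-P(z,B')\big)=\|D\|_2^2\neq0.
\]
By (a), applied to $\Hom(\Lambda\oplus U\oplus U,V)$, the polynomial $P(z,B)-P(z,B')$ is $d$-reducible. Setting $B'=0$, so is $P(z,B)-P(z,0)$. This is a combination of the entries of $\cQ[(z,B)]$, so it equals $H(\cQ'[(z,B)])$ for some $H$. Thus
\[
D(z)=\e(P(z,0))\cdot\E_B\e\big(H(\cQ'[(z,B)])\big).
\]
The first term is a function of $\cQ[z]$, and the second is a dual function of $\cQ'$.
\end{proof}

\subsection{Realizing Profiles}

In the next theorem the set of $n$ does not depend on $U$. This will allow us to take $U=V_n$.

\begin{theorem}\label{thm:realize}
Let $\cQ$ be a system on $V$. For most $n$ the following holds: for every finite module $U$ and every $A_0\in\Hom(U,V_n)$, the set of $A\in\Hom(U,V)$ with $\cQ[A]=\cQ_n[A_0]$ has positive measure.
\end{theorem}
\begin{proof}
We induct on the degree bound $d$. If $d=0$, each $Q_n$ is a constant from a finite set, and equals $Q$ for most $n$. For $d\geq1$, take $\cQ'$ and $\mathcal N$ from Lemma \ref{lem:lower}, and let $n\in\mathcal N$ satisfy the conclusion for $\cQ'$. Then $E=\{A:\cQ'[A]=\cQ'_n[A_0]\}$ has positive measure. Let the values of $\cQ$ and $\cQ_n$ lie in $M^{-1}\Z/\Z$. For $\lambda$ uniform modulo $M$,
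\[
\mu\{A\in E:\cQ[A]=\cQ_n[A_0]\}=\E_\lambda\E_A1_E(A)\,\e\big(\lambda\cdot\cQ[A]-\lambda\cdot\cQ_n[A_0]\big).
\]
If $\lambda\cdot\cQ$ is $d$-reducible, the phase vanishes on $E$ by Lemma \ref{lem:lower}, and the inner average is $\mu(E)$. If it is not, expand $1_E$ as a linear combination of functions $\e(P')$ with $\deg P'\leq d-1$. No $\lambda\cdot\cQ+P'$ is $d$-reducible, so the inner average is $0$ by Theorem \ref{thm:dual}(a). Since $\lambda=0$ is of the first kind, the total is positive.
\end{proof}

\subsection{Closed Partitions and Decomposition}

\begin{definition}[Closed partition]
A finite partition $\cB$ of $V$ into algebraic sets is {\em closed} if the following holds. Let $u_1,\dots,u_r$ be primitive elements of a finite module $U$, let $C_1,\dots,C_r$ be cells of $\cB$, and suppose that
$E=\{A\in\Hom(U,V):Au_j\in C_j\text{ for all }j\}$
has positive measure. Then, conditioned on $E$, each $Au_j$ is uniform in $C_j$.
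\end{definition}

\begin{lemma}\label{lem:closed}
Every polynomial factor has a closed refinement.
\end{lemma}
\begin{proof}
Let $\cQ$ consist of the polynomials defining the factor, and let $\mathcal D$ be the set of its dual functions, up to equality almost everywhere. Sums and products of dual functions are dual functions, as one sees by taking the direct sum of the two modules. Taking $U=0$ shows that $\mathcal D$ contains every function of the given factor. By Theorem \ref{thm:dual}(b), $\mathcal D$ is a unital subalgebra of the functions on the finitely many cells of a factor $\cC$. It therefore consists of all functions constant on the cells of some coarsening $\cB$ of $\cC$. This $\cB$ refines the given factor up to null sets, and hence exactly, by Lemma \ref{lem:warning}.

To check that $\cB$ is closed, consider $Au_1$. As $u_1$ is primitive, we can write $U=\Lambda\oplus U'$ with $u_1=(1,0)$. Given $E$, the density of $Au_1$ is proportional to
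\[
D(z)=\E_{B\in\Hom(U',V)}\prod_j1_{C_j}\big((z,B)u_j\big).
\]
Since $1_{C_j}\in\mathcal D$, we have $1_{C_j}(y)=\E_{B_j}\Phi_j(\cQ[(y,B_j)])$ for almost every $y$, for suitable $\Phi_j$. The point $(z,B)u_j$ is uniform, so for almost every $z$,
\[
D(z)=\E_{B,B_1,\dots,B_r}\prod_j\Phi_j\Big(\cQ\big[\big((z,B)u_j,B_j\big)\big]\Big).
\]
Each map $((z,B)u_j,B_j)$ is the composition of $(z,B,B_1,\dots,B_r)$ with a fixed homomorphism. Hence $D\in\mathcal D$, and $D$ is almost everywhere constant on $C_1$. It vanishes outside $C_1$, so $Au_1$ is uniform in $C_1$.
\end{proof}

Let $\cZ$ be the $\sigma$-algebra generated by all polynomials on $V$.

\begin{theorem}[Decomposition]\label{thm:decomp}
Let $\bar f$ be a measurable function on $V$ with finitely many values, and let $F_c=\E[1_{\bar f=c}\mid\cZ]$. There are closed partitions $\cB_1,\cB_2,\dots$, each refining the previous one, such that every $F_c$ is measurable with respect to the $\sigma$-algebra they generate. Moreover, for pairwise independent primitive forms $b_1,\dots,b_r\in\Lambda^\ell$ and any values $c_1,\dots,c_r$,
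\begin{equation}\label{eq:count}
\Pr_{y\in V^\ell}\big[\bar f(b_j(y))=c_j\text{ for all }j\big]=\E_{y\in V^\ell}\prod_jF_{c_j}(b_j(y)).
\end{equation}
\end{theorem}
\begin{proof}
The $F_c$ are measurable with respect to countably many polynomials $P_1,P_2,\dots$. Let $\cB_0$ be trivial, and obtain $\cB_k$ by applying Lemma \ref{lem:closed} to a factor that refines $\cB_{k-1}$ and includes $P_k$.

The function $1_{\bar f=c}-F_c$ is orthogonal to $\e(P)$ for every polynomial $P$. Represent it by functions $V_n\to[-1,1]$. Each of their Gowers norms tends to $0$, since otherwise Theorem \ref{thm:inverse}, with its polynomials normalized to vanish at $0$, would give a correlating polynomial on $V$. Now (\ref{eq:count}) follows from Lemma \ref{lem:gvn} by replacing one factor at a time. The case $r=1$ is immediate.
\end{proof}

\section{Counting and Testability}\label{sec:count}

\subsection{Counting Patterns inside Cells}

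Keep the notation of Theorem \ref{thm:decomp}. Let $S_c=\{F_c>0\}$ be the set where $c$ is permitted, and let $\cB_k(z)$ be the cell containing $z$. Call $z$ a {\em density point} of $S_c$ if $\mu(S_c\mid\cB_k(z))\to1$ as $k\to\infty$. By martingale convergence, almost every point of $S_c$ is a density point.

\begin{lemma}\label{lem:count}
Let $b_1,\dots,b_r$ be pairwise independent primitive forms. If there is even one $y^0\in V^\ell$ such that each $b_j(y^0)$ is a density point of $S_{c_j}$, then the probability in (\ref{eq:count}) is positive.
\end{lemma}
\begin{proof}
Choose $k$ such that the cells $C_j=\cB_k(b_j(y^0))$ satisfy $\mu(S_{c_j}\mid C_j)>1-1/r$. The set $E=\{y:b_j(y)\in C_j\text{ for all }j\}$ is algebraic and contains $y^0$, so it has positive measure. Identify $V^\ell$ with $\Hom(\Lambda^\ell,V)$. Since $\cB_k$ is closed, each $b_j(y)$ is uniform in $C_j$ given $E$. By the union bound, with positive probability $b_j(y)\in S_{c_j}$ for all $j$. So the right side of (\ref{eq:count}) is positive.
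\end{proof}

\subsection{The Proof of Testability}

\begin{proof}[Proof of Theorem \ref{thm:removal}]
Suppose the theorem fails for $\cA$ and $\eps$, and enumerate the countable collection $\cA$. For each $n$ there is a function $f_n:V_n\to[R]$ in which the first $n$ constraints have density at most $1/n$, but which cannot be repaired as required. In the limit $f:V\to[R]$, every member of $\cA$ has density $0$.

{\em Permitted values.} We handle proportional forms by recording all unit multiples of a point together, as in \cite{TiZ19}. Let $\bar f(z)=(f(sz))_{s\in\Lambda^\times}$, and use the same notation for other functions. Units act on the set $[R]^{\Lambda^\times}$ of values by $(t\cdot c)(s)=c(st)$, and $\bar f(tz)=t\cdot\bar f(z)$. Apply Theorem \ref{thm:decomp} to $\bar f$. By the definition of conditional expectation,
\begin{equation}\label{eq:own}
z\in S_{\bar f(z)}\quad\text{for almost every }z.
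\end{equation}
Multiplication by a unit $t$ preserves $\mu$ and $\cZ$, so $F_{t\cdot c}(tz)=F_c(z)$ almost everywhere. Hence almost every $z$ is {\em good}, meaning that:
\begin{itemize}
\item $z$ lies in some $S_c$, and is a density point of every $S_c$ containing it;
\item for all $c$ and all units $t$, $z\in S_c$ if and only if $tz\in S_{t\cdot c}$.
\end{itemize}

{\em Choosing a partition and an index.} By martingale convergence and (\ref{eq:own}),
\[
\sum_c\sum_{C\in\cB_k}\mu(C\cap\{\bar f=c\})\,\mu(V\setminus S_c\mid C)\ \longrightarrow\ \sum_c\mu(\{\bar f=c\}\setminus S_c)=0.
\]
Fix $\cB=\cB_k$ for which the left side is less than $\eps$. Let $\cQ$ be a finite list of polynomials on $V$ whose values determine the cell of $\cB$. For $n$ satisfying Theorem \ref{thm:realize}, every tuple of values that $\cQ_n$ takes at a point $x\in V_n$ is also taken by $\cQ$ on $V$, and so determines a cell $C(x)$ of $\cB$. The fraction of $x$ with $C(x)=C$ and $\bar f_n(x)=c$ tends to $\mu(C\cap\{\bar f=c\})$. We can therefore fix one such $n$ with
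\begin{equation}\label{eq:error}
\E_{x\in V_n}\mu\big(V\setminus S_{\bar f_n(x)}\mid C(x)\big)<\eps.
\end{equation}

{\em The random homomorphism.} Apply Theorem \ref{thm:realize} with $U=V_n$ and $A_0$ the identity. It shows that
\[
E=\{A\in\Hom(V_n,V):Ax\in C(x)\text{ for all primitive }x\in V_n\}
\]
has positive measure. Draw $A$ uniformly from $E$. Since $\cB$ is closed, $Ax$ is uniform in $C(x)$ for every primitive $x$. There are finitely many such $x$, so almost surely all these points are good. Call a primitive $x$ {\em wrong} if $Ax\notin S_{\bar f_n(x)}$. By (\ref{eq:error}), we can fix $A$ such that $Ax$ is good for all primitive $x$ and fewer than $\eps|V_n|$ points are wrong.

{\em Cleanup.} Units act freely on primitive elements, and by goodness the wrong points form a union of orbits. In each such orbit pick a point $x$ and a value $c$ with $Ax\in S_c$, and set $g(tx)=c(t)$ for all units $t$. Then $\bar g(tx)=t\cdot c$ and $A(tx)\in S_{t\cdot c}$. Elsewhere set $g=f_n$. Now $Ax$ is a density point of $S_{\bar g(x)}$ for every primitive $x$.

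By the choice of $f_n$, some constraint $(a_i,\sigma_i)_i$ of $\cA$ has a proper occurrence $x\in V_n^\ell$ in $g$. By admissibility, $a_i=t_ib_{j(i)}$ for units $t_i$ and pairwise independent forms $b_j$ chosen among the $a_i$. Put $c_j=\bar g(b_j(x))$, so that $c_{j(i)}(t_i)=\sigma_i$. Lemma \ref{lem:count} applies with $y^0=(Ax_1,\dots,Ax_\ell)$. It gives a set of $y$ of positive measure with $\bar f(b_j(y))=c_j$ for all $j$. Every such $y$ is an occurrence of the constraint in $f$, which contradicts its having density $0$.
\end{proof}

\section{Groups of Unbounded Exponent}\label{sec:unbounded}

\subsection{Failure in Cyclic Groups}\label{sec:fail}

\begin{proof}[Proof of Theorem \ref{thm:fail}]
For each of the six nonconstant maps $\tau:\Z/3\Z\to[2]$, take the forms $x+\omega\cdot h$, for $\omega\in\{0,1\}^{44}$, with labels $\tau(|\omega|)$. The difference of two distinct forms does not involve $x$ and has a coefficient $\pm1$. So these constraints are admissible over every $\Z/m\Z$.

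Every $\cA$-free $g$ on $\Z/3^k\Z$ is constant. Otherwise the periods of $g$ form a proper subgroup, and there is a non-period $d$ such that $3d$ is a period. Choose $x$ with $g(x+d)\neq g(x)$. Then $(x,d,\dots,d)$ is an occurrence, with $\tau(t)=g(x+td)$.

Let $f_k$ be Rado's coloring: $f_k(y)$ is the least significant nonzero ternary digit of $y$, and $f_k(0)=1$. It takes each value on at least a third of the points. It remains to show that every occurrence $(x,h)$ in $f_k$ has $3h_i=0$ for some $i$, since this event has probability at most $44\cdot3^{1-k}$.

Suppose not. Write $v(\cdot)$ for the $3$-adic valuation, with $v(0)=k$, and note that $f_k(y+y')=f_k(y)$ when $v(y')>v(y)$. Say $h_1$ has the least valuation $s$ among the $h_i$, so that $s\leq k-2$. Some $y\in\{x,x+h_1\}$ has $v(y)\leq s$. If two directions $h_i,h_j$ had valuation greater than $s$, then $y$, $y+h_i$ and $y+h_i+h_j$ would have the same color, and $\tau$ would be constant. So at least $43$ directions have valuation $s$. They lie in six classes modulo $3^{s+2}$, so eight of them lie in one class.

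For $0\leq t\leq8$ let $y_t$ be $x$ plus the first $t$ of these eight directions. Then $f_k(y_t)=\tau(t)$. If $v(x)<s$, then $\tau$ is again constant. Otherwise the $y_t$ run through all nine multiples of $3^s$ modulo $3^{s+2}$. The two indices with $y_t\equiv3^{s+1}$ and $y_{t'}\equiv2\cdot3^{s+1}$ are congruent modulo $3$, yet $\tau(t)=1$ and $\tau(t')=2$. This is a contradiction.
\end{proof}

Ignoring degenerate occurrences does not help. For a prime $p$ large in terms of $k$, consider $f(x,y)=f_k(x)$ on the cyclic group $\Z/3^k\Z\times\Z/p\Z$. The densities are unchanged. If $g$ is $1/4$-close to $f$, at least a quarter of the slices $g(\cdot,y)$ are nonconstant. So one nonconstant slice is repeated on a set $Y$ of density at least $2^{-3^k}/4$. By Cauchy-Schwarz, $Y$ contains a proportion of all $44$-dimensional cubes that is bounded below independently of $p$, and hence a cube with distinct nonzero vertices. Pairing it with an occurrence in the slice gives an occurrence in $g$ whose points are distinct and nonzero.

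\subsection{Tools for the Integers}

For Theorem \ref{thm:Z} the random homomorphism becomes a random arithmetic progression, and polynomials become nilsequences. We use the terminology of Green and Tao \cite{GT10}. Let $N_n\to\infty$, and let $I=[N]$ be the ultraproduct of the $[N_n]$, with Loeb measure $\mu$.

Given a filtered nilmanifold $X=G/\Gamma$ of degree at most $s$, a modulus $q$, and polynomial sequences $\psi_n:\Z\to G$, put
\[
\Omega=X\times\Z/q\Z\times[0,1],\qquad\pi_n(x)=(\psi_n(x)\Gamma,\ x\bmod q,\ x/N_n).
\]
We give $\Omega$ its natural probability measure, and write $\pi:I\to\Omega$ and $\psi(x)\Gamma$ for the limits. A {\em nilsequence} of degree at most $s$ on $I$ is a function $\theta\circ\pi$ with $\theta$ Lipschitz. Call $\pi$ {\em irrational} if $\psi_n$ is $(A_n,N_n)$-irrational with $A_n\to\infty$.

For finite $\Psi\subset\Z^k$, the Leibman group $G_\Psi\leq G^\Psi$ is generated by the elements $(\gamma^{v(u)})_{u\in\Psi}$, where $i\geq1$, $\gamma\in G_{(i)}$, and $v$ is a real polynomial of degree at most $i$. It contains the diagonal. Its image $X_\Psi\subseteq X^\Psi$ is a nilmanifold, with Haar measure $\nu_\Psi$. We quote four results.

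\begin{enumerate}
\item[(N1)] {\em Inverse theorem} (\cite{GTZ12}, with the converse in \cite{GTZ11}). For $s\geq1$, a bounded measurable function on $I$ has $U^{s+1}$ norm zero if and only if it is orthogonal to all nilsequences of degree at most $s$. Also, by the generalized von Neumann theorem \cite{GT10}, an average of a product of bounded functions along distinct affine forms vanishes if one of the functions has all Gowers norms zero.
\item[(N2)] {\em Regularity} \cite{GT10}. Given $s$, $\eta>0$ and a growth function $\mathcal F$, every $[0,1]$-valued function on $[N_n]$ is, for some $M=O_{s,\eta,\mathcal F}(1)$, a sum of three functions bounded by $1$: an $(\mathcal F(M),N_n)$-irrational virtual nilsequence of degree at most $s$ and complexity at most $M$, a function of $L^2$ norm at most $\eta$, and a function of $U^{s+1}$ norm at most $1/\mathcal F(M)$.
\item[(N3)] {\em Counting} \cite{GT10}. Let $\pi$ be irrational. As $(z,d)\in\Z^{1+k}$ ranges over a fixed residue class, with $(z,d)/N_n$ in a fixed box in $[-1,1]^{1+k}$, the tuple $(\psi_n(z+u\cdot d)\Gamma)_{u\in\Psi}$ becomes equidistributed for $\nu_\Psi$. In particular $\pi$ preserves measure. Moreover, for every polynomial sequence these tuples lie in $X_\Psi$. (Affine systems have the flag property required in the revised version of \cite{GT10}.)
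\item[(N4)] {\em Szemer\'edi's theorem with counting} \cite{FGR88}. For integer affine forms $a_i$ and a set $T\subseteq I$ of positive measure, the set of $y$ with $a_i(y)\in T$ for all $i$ has positive measure, where $\ell$-tuples are counted with weight $N^{-\ell}$.
\end{enumerate}

Let $\cZ$ now be the $\sigma$-algebra generated by all nilsequences on $I$.

\begin{lemma}\label{lem:approx}
For $S_1,\dots,S_R\in\cZ$ and $\eta>0$, there are an irrational $\pi$ and continuous $\theta_c:\Omega\to[0,1]$ with $\sum_c\|1_{S_c}-\theta_c\circ\pi\|_1<\eta$.
\end{lemma}
\begin{proof}
Each $1_{S_c}$ is a $2^R$-Lipschitz, $[0,1]$-valued function of $h=\sum_c2^{-c}1_{S_c}$. So it suffices to approximate $h$ by an irrational nilsequence, to within any given $2\eta'$ in $L^2$. Nilsequences form an algebra closed under truncation, so some $[0,1]$-valued nilsequence $h'=\lim h'_n$, of degree at most $s$ say, has $\|h-h'\|_2\leq\eta'$.

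There is an $M$ such that, for every $A$, most $h'_n$ have a decomposition as in (N2) with complexity at most $M$, $L^2$ error $\eta'$, and $A$ in place of $\mathcal F(M)$. Otherwise we could choose a failing $A(M)$ for each $M$, and contradict (N2) with a growth function dominating $A(\cdot)$.

Let $A$ tend to infinity slowly with $n$. There are finitely many nilmanifolds and moduli of complexity at most $M$, so by the Arzel\`a-Ascoli theorem $h'=\theta\circ\pi+h_2+h_3$, with $\pi$ irrational, $\|h_2\|_{U^{s+1}}=0$ and $\|h_3\|_2\leq\eta'$. By (N1), $h_2$ is orthogonal to $h'-\theta\circ\pi$. Therefore $\|h'-\theta\circ\pi\|_2\leq\eta'$.
\end{proof}

The next two lemmas play the role of closed partitions.

\begin{lemma}\label{lem:wedge}
Let $\Psi\subset\Z$ be finite with $0\in\Psi$, and let $\Psi'=(\Psi\times\{0\})\cup(\{0\}\times\Psi)$. For continuous $w:X_\Psi\to\R$, the conditional expectation of $w(y)$ given $y_0$ is a continuous function $w_0(y_0)$. Moreover $\tilde w(y)=w(y)-w_0(y_0)$ satisfies $\int\tilde w(y)\tilde w(y')\,d\nu_{\Psi'}=0$, where $y,y'$ are the restrictions to the two axes.
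\end{lemma}
\begin{proof}
Let $H$ be the kernel of the projection $G_\Psi\to G$ to coordinate $0$. It acts transitively on each fiber of $y\mapsto y_0$. Indeed, after right multiplication by a diagonal element of $\Gamma^\Psi$, representatives of two points in one fiber agree at $0$. Each fiber thus has a unique $H$-invariant probability measure. These measures disintegrate $\nu_\Psi$, and they are diagonal translates of one another, so $w_0$ is continuous.

The generators of $G_\Psi$ with $v(0)=0$ generate $H$ as a normal subgroup, since modulo them every generator is diagonal. For such a generator $\zeta$ we have $(\zeta,1)\in G_{\Psi'}$, by viewing $v$ as a polynomial in the first of two variables. As $G_{\Psi'}$ projects onto $G_\Psi$, conjugation gives $H\times\{1\}\subseteq G_{\Psi'}$. Under $\nu_{\Psi'}$, the law of $y$ given $y'$ is therefore $H$-invariant and supported on the fiber over $y'_0$. So $\tilde w(y)$ has conditional mean zero.
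\end{proof}

\begin{lemma}\label{lem:prog}
Let $\pi$ be irrational and let $K$ be a positive integer. Let $y\in X_{[K]}$ and $\alpha,\beta>0$ be independent random variables with continuous densities $w,\phi_1,\phi_2$ (on $X_{[K]}$, $\R$ and $\R$), where always $\alpha+K\beta<1$. Let $\rho_x$ be the density on $\Omega$ of
\[
\omega_x=(y_x,\ x\bmod q,\ \alpha+x\beta).
\]
Then there is a probability density on pairs $(a,d)\in I^2$ under which $a+xd$ has density $\rho_x\circ\pi$ on $I$, for every $x\in[K]$.
\end{lemma}
\begin{proof}
Take
\[
W(a,d)=\phi_1(a/N)\,\phi_2(d/N)\cdot q^2\,1[a\equiv0,\ d\equiv1\ (\mathrm{mod}\ q)]\cdot w\big((\psi(a+ud)\Gamma)_{u\in[K]}\big).
\]
This has integral $1$ by (N3). The density of $a+xd$ at $z$ is $\E_{d\in I}W(z-xd,d)$. Write $w(y)=w_x(y_x)+\tilde w(y)$, using Lemma \ref{lem:wedge} with $\Psi=[K]-x$. Here $w_x$ is the density of $y_x$, and this term contributes
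\[
w_x(\psi(z)\Gamma)\cdot q\,1[z\equiv x\ (\mathrm{mod}\ q)]\cdot\int\phi_1(z/N-xt)\phi_2(t)\,dt=\rho_x(\pi(z)).
\]
The squared $L^2$ norm of the contribution of $\tilde w$ is an average over $(z,d,d')$ along the configuration $\Psi'$. Its weight depends only on residues modulo $q$ and, continuously, on $(z,d,d')/N$. By (N3) this average is a multiple of $\int\tilde w(y)\tilde w(y')\,d\nu_{\Psi'}=0$.
\end{proof}

\subsection{Testability over the Integers}

\begin{proof}[Proof of Theorem \ref{thm:Z}]
We may assume that the forms in each constraint are distinct. If the theorem fails, there are $\eps$-far functions $f_n:[N_n]\to[R]$ in which the first $n$ constraints have density at most $1/n$. Then $N_n\to\infty$, since a function appearing infinitely often would be $\cA$-free. Let $f$ be the limit, and put $F_c=\E[1_{f=c}\mid\cZ]$ and $S_c=\{F_c>0\}$. As before, $z\in S_{f(z)}$ almost everywhere. By (N1), for every constraint in $\cA$,
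\begin{equation}\label{eq:null}
\{z:a_i(z)\in S_{\sigma_i}\text{ for all }i\}\quad\text{has measure zero.}
\end{equation}
Apply Lemma \ref{lem:approx} with $\eta=\eps/6$. Then $\E_z[1-\theta_{f(z)}(\pi(z))]<\eta$, so for most $n$,
\begin{equation}\label{eq:fit}
\E_{x\in[N_n]}\big[1-\theta_{f_n(x)}(\pi_n(x))\big]<\eta.
\end{equation}

{\em The random progression.} Choose $0<\tau\leq1/8$ and a compact neighborhood $O$ of the identity in $G$ such that $|\theta_c(\gamma\xi,r,t')-\theta_c(\xi,r,t)|\leq\eta$ whenever $\gamma\in O$ and $|t-t'|\leq2\tau$. Let $\gamma$ and $\alpha$ be independent, with continuous densities $\kappa$ and $\phi_1$ supported in $O$ and $(0,\tau)$. For $\xi'\in X$ let $k(\cdot,\xi')$ be the density of $\gamma\xi'$. With Haar measure normalized so that $\Gamma$ has covolume $1$, we have $k(u\Gamma,u'\Gamma)=\sum_{\lambda\in\Gamma}\kappa(u\lambda u'^{-1})$. So $k$ is continuous, and $\int k(\xi,\xi')\,d\xi'=1$ because $G$ is unimodular.

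By the equidistribution of $\pi_n$,
\[
\E_{x\in[N_n]}k(\xi,\psi_n(x)\Gamma)\cdot q\,1[x\equiv r\ (\mathrm{mod}\ q)]\cdot\phi_1\Big(t-(1-2\tau)\frac x{N_n}\Big)\ \longrightarrow\ \int_0^1\phi_1(t-(1-2\tau)s)\,ds\leq\frac43.
\]
By equicontinuity the convergence is uniform in $(\xi,r,t)\in\Omega$. Fix an $n$ for which (\ref{eq:fit}) holds and the left side is at most $3/2$ everywhere, and put $K=N_n$.

The point $(\psi_n(x)\Gamma)_{x\in[K]}$ lies in $X_{[K]}$. Choose further independent random variables $y'\in X_{[K]}$ and $\beta$, with continuous densities supported very near this point and very near $(1-2\tau)/K$. Apply Lemma \ref{lem:prog} to $y=\gamma y'$, $\alpha$ and $\beta$. If the two supports are small enough, continuity gives
\[
\E_{x\in[K]}\rho_x\leq2\quad\text{on }\Omega,\qquad|\theta_c(\omega_x)-\theta_c(\pi_n(x))|\leq2\eta\quad\text{for all }c,x.
\]
The resulting random progression therefore satisfies
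\begin{align*}
\E_{x\in[K]}\Pr\big[a+xd\notin S_{f_n(x)}\big]
&\leq\E_{x\in[K]}\E\big[1-\theta_{f_n(x)}(\omega_x)\big]+\sum_c\int|1_{S_c}-\theta_c\circ\pi|\cdot\E_{x\in[K]}(\rho_x\circ\pi)\,d\mu\\
&\leq3\eta+2\eta<\eps.
\end{align*}

{\em Cleanup.} Almost surely every $a+xd$ lies in some $S_c$, and there are only finitely many functions on $[K]$. Hence for some $g:[K]\to[R]$ that is $\eps$-close to $f_n$, the pairs $(a,d)$ with $a+xd\in S_{g(x)}$ for all $x\in[K]$ form a set of positive measure. By Fubini's theorem, fix $d$ for which the set $T$ of such $a$ has positive measure.

Since $f_n$ is $\eps$-far, some constraint $(a_i,\sigma_i)_i$ of $\cA$ has an occurrence $x\in\Z^\ell$ in $g$. By (N4), the $u$ with $a_i(u)\in T$ for all $i$ form a set of positive measure. For each such $u$,
\[
a_i(u+dx)=a_i(u)+a_i(x)\,d\in S_{g(a_i(x))}=S_{\sigma_i}\quad\text{for all }i.
\]
Translation by $dx$ preserves measure, so this contradicts (\ref{eq:null}).
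\end{proof}

\end{document}
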